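\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1.4in,bottom=1.4in,left=1in,right=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Assumption}{Assumption}
\newtheorem*{Question}{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
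\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\Iw}{Iw}

\title{The infinite fern for $\GL_2$ over CM fields:\\ components through the base-change locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\paragraph{Abstract.} Let $F$ be a CM field of degree $2d$ that contains an imaginary quadratic field, and let $p$ be an odd prime that splits completely in $F$. Classical points are expected to be sparse in the deformation spaces of two-dimensional Galois representations of $F$. We show that the theorem of Gouv\^ea and Mazur nevertheless holds for generic irreducible residual representations that come from Hilbert modular forms, once classical points are replaced by points of the eigenvariety. The Zariski closure of the eigenvariety has dimension at least $3d$, which is the conjectural dimension of the deformation space, and it is the whole space in the unobstructed case. For Bianchi forms, we obtain density in a component through the base change of any ordinary form with large residual image, without an unobstructedness hypothesis.
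}

\tableofcontents

\section{Introduction}

\subsection{Background}

In \cite{GM}, F. Gouv\^ea and B. Mazur proved that the Galois representations of modular forms are Zariski dense in the deformation space of an unobstructed modular residual representation. Their argument uses the \emph{infinite fern}. A modular point lies on two Coleman families, one for each $p$-stabilisation, and each family contains many further modular points. The image of the eigencurve therefore has a Zariski closure of larger dimension than the eigencurve itself.

This result has been extended in many directions. G. B\"ockle relaxed the unobstructedness hypothesis (\cite{Bockle}), and G. Chenevier treated Hilbert modular forms and unitary groups in three variables (\cite{Chenevier}). Polarised representations of any dimension are studied in \cite{Allen, HMS, HS}, and residually reducible representations over $\Q$ in \cite{Zhang}. In all of these works the underlying group has discrete series, and the eigenvariety has a dense set of classical points.

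Over a CM field $F$ of degree $2d$, the group $\GL_2$ has no discrete series. F. Calegari and Mazur found ordinary Bianchi families with only finitely many classical points (\cite{CM}; see also \cite{Serban}), and classical points are not expected to be dense in the deformation space. The eigenvariety still exists (\cite{AS, Urban, Hansen, Fu}), but it is small. With the determinant fixed, its expected dimension is $d$, whereas the deformation space and the big Hecke algebra should have dimension $3d$ (see \cite{Emerton}). What remains of the density problem is the following.

\begin{Question}
Is the image of the eigenvariety for $\GL_2/F$ Zariski dense in the deformation space?
\end{Question}

Base change from the maximal totally real subfield produces a subvariety of dimension at least $2d$ in the closure of this image. We know of no earlier result that reaches $3d$. The closest work is that of T. Gee and J. Newton (\cite{GN}). They identify the deformation ring with the big Hecke algebra, assuming a vanishing conjecture for mod $p$ cohomology and local--global compatibility at $p$ (see \cite{Ivancic} for recent work on the latter). Their theorem concerns all of completed cohomology, while the Question concerns its finite-slope part. In this paper, we answer the Question for residual representations that arise by base change, under the same unobstructedness hypothesis as in \cite{GM}. In the Bianchi case, we also prove a density theorem without that hypothesis.

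\subsection{Main results}

Suppose that $F$ contains an imaginary quadratic field and that the odd prime $p$ splits completely in $F$. Let $F^+$ be the maximal totally real subfield. Fix a cuspidal Hilbert eigenform $f$ over $F^+$, of regular algebraic weight and of level prime to $p$, with Galois representation $\rho_f$. We assume that $\rhobar := \rhobar_f|_{G_F}$ is absolutely irreducible and decomposed generic (Assumption \ref{Assumption: generic}).

Let $R$ be the ring of deformations of $\rhobar$ that are unramified outside a suitable finite set $\Sigma$ and have the same determinant as $\rho_f$. Let $\bbT$ be the corresponding big Hecke algebra, which is a quotient of $R$, and put $X := \Spec R[1/p]$. A closed point of $X$ is a \emph{finite-slope point} if it is the image of a point of the eigenvariety. The \emph{base-change locus} is the Zariski closure of the points that come from Hilbert eigenforms of a fixed level prime to $p$. Precise definitions are in \S\ref{section: preliminaries}.

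\begin{Theorem}[Theorem \ref{Theorem: fern} and Corollary \ref{Corollary: unobstructed}]\label{Theorem: intro CM}
Let $Y$ be an irreducible component of the base-change locus.
\begin{enumerate}
\item[(i)] There is an irreducible closed subset $Z_Y$, with $Y\subset Z_Y\subset \Spec\bbT[1/p]$, in which the finite-slope points are Zariski dense and which satisfies
\[
\dim Z_Y\geq \dim Y+d\geq 3d.
\]
\item[(ii)] If $H^2(G_{F,\Sigma},\ad^0\rho_y)=0$ for one closed point $y$ of $Y$, then $Z_Y$ is an irreducible component of $X$.
\item[(iii)] If $H^2(G_{F,\Sigma},\ad^0\rhobar)=0$, then the finite-slope points are Zariski dense in $\Spec R$, and $R\simeq\bbT$.
\end{enumerate}
\end{Theorem}

For imaginary quadratic fields, we can do without a hypothesis on $H^2$.

\begin{Theorem}[Theorem \ref{Theorem: Bianchi}]\label{Theorem: intro Bianchi}
Let $F$ be imaginary quadratic and let $p\geq 7$ split in $F$ as $\frakp\overline{\frakp}$. Suppose that $f$ is ordinary at $p$ and that the image of $\rhobar_f$ contains $\SL_2(\F_p)$. Then the base change of $f$ lies on a three-dimensional irreducible component of $X$ in which the finite-slope points are Zariski dense. The finite-slope points that are crystalline at $\frakp$ are already dense in this component.
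\end{Theorem}

For instance, the theorem applies to $f=\Delta$, $p=11$ and $F=\Q(\sqrt{-2})$.

The fern cannot be iterated over $F$, because a typical family through a classical point is not expected to contain further classical points. We use a single generation of families instead. Each place $v\mid p$ of $F^+$ splits into two places of $F$, and we refine a base-change form in opposite ways at these two places. The eigenvariety has dimension at least $d$ at such a \emph{mixed point}. A nearby point whose Galois representation descends to $F^+$ has two different triangulations at each $v$, and this prevents its weight from moving. So the families through a mixed point meet $Y$ in an isolated point. The images of the mixed points are dense in $Y$, and Krull's height theorem then shows that $Y$ has codimension at least $d$ in the closure of these families.

Comparing the two refinements of one form is the idea of \cite{GM} and \cite{Chenevier}. The dimension bound on the eigenvariety follows Newton's argument in the appendix to \cite{Hansen}. At non-classical points, we rely on a theorem of V. McDonald (\cite{McDonald}), which provides the triangulations.

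\begin{Remark}
The Question remains open in the following cases.
\begin{enumerate}
\item[(i)] We prove nothing about components of $X$ that contain no component of the base-change locus. In particular, residual representations that do not descend to $F^+$ are not treated.
\item[(ii)] Mazur's dimension conjecture predicts that every component of $X$ has dimension $3d$. By Theorem \ref{Theorem: intro CM} (i), it implies that $Z_Y$ is always a component. We prove the required upper bound only in the situations stated above.
\item[(iii)] We need $p$ to split completely, so that both refinements of a form can have non-critical slope.
\end{enumerate}
\end{Remark}

\subsection{Leitfaden of the paper}

In \S\ref{section: preliminaries}, we introduce the deformation spaces and the eigenvariety, and we bound the dimension of the latter at classical points. In \S\ref{section: families}, we prove a lemma on pairs of triangulations and apply it first to Hilbert modular families and then to mixed points. The density theorems are proved in \S\ref{section: density}.

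\subsection*{Notation and conventions}
\begin{itemize}
\item The fields $F$, $F^+$ and the prime $p$ are as above, and $d=[F^+:\Q]$. For each place $v\mid p$ of $F^+$, we write $\tilde v$ and $\tilde v^c$ for the two places of $F$ above it. All three completions are $\Q_p$.
\item We fix an isomorphism $\overline{\Q}_p\simeq\C$ and a large finite extension $E/\Q_p$, with ring of integers $\calO$ and residue field $k$. Points of rigid spaces have residue fields finite over $E$.
\item The Artin map sends uniformisers to geometric Frobenius elements, and the cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. A character of $\Q_p^\times$ is \emph{algebraic} if it is $z^m$ for some $m\in\Z$. We normalise weights by $\wt(z^m)=-m$, and $\unr(a)$ is the unramified character with $p\mapsto a$.
\item We write $\calR(\eta)$ for the rank-one $(\varphi,\Gamma)$-module over the Robba ring attached to a character $\eta$. If there is a non-zero map $\calR(\eta)\to\calR(\eta')$, then $\eta/\eta'$ is algebraic (\cite{Colmez}).
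\item We use the following standard \emph{openness property}. Let $g$ be a morphism from a rigid space $\calC$ to a smooth rigid space of dimension $n$. If $c$ is isolated in its fibre and $\dim_c\calC\geq n$, then the image of every neighbourhood of $c$ contains a neighbourhood of $g(c)$. Indeed, $g$ restricts to a finite map between arbitrarily small affinoid neighbourhoods with connected target, and this map is surjective for dimension reasons.
\end{itemize}

\section{Preliminaries on deformation spaces and eigenvarieties}\label{section: preliminaries}

The Galois side is set up in \S\ref{subsection: deformation}. In \S\ref{subsection: eigenvariety}, we recall the eigenvariety and state McDonald's theorem. The dimension bound is proved in \S\ref{subsection: dimension}.

\subsection{Deformation spaces and the base-change locus}\label{subsection: deformation}

Choose an integer $N\geq4$, prime to $p$, such that $f$ has level $\Gamma_1(N)$. Choose a finite set of primes $\Sigma$ containing the divisors of $pN\operatorname{disc}(F)$, and a neat compact open subgroup $K^p=\prod_{u\nmid p} K_u$ of $\GL_2(\A_F^{p,\infty})$ that is contained in the subgroup of level $\Gamma_1(N)$ and is maximal away from $\Sigma$. Let $G_{F,\Sigma}\subset G_{F^+,\Sigma}$ be the Galois groups of the maximal extension unramified outside $\Sigma$ and $\infty$. Throughout, we impose the following condition.

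\begin{Assumption}\label{Assumption: generic}
The representation $\rhobar=\rhobar_f|_{G_{F,\Sigma}}$ is absolutely irreducible. It is also decomposed generic: there is a prime $\ell\notin\Sigma$, split completely in $F$, such that at every place of $F$ above $\ell$ the ratio of the Frobenius eigenvalues of $\rhobar$ is not $1$, $\ell$ or $\ell^{-1}$.
\end{Assumption}

Put $\chi:=\det\rho_f$. This is a power of $\varepsilon$ times a finite-order character that is unramified at $p$. Let $R$ (resp., $R^+$) be the universal ring for deformations with determinant $\chi$ of the representation $\rhobar$ of $G_{F,\Sigma}$ (resp., $\rhobar_f$ of $G_{F^+,\Sigma}$). Since $p$ is odd, restriction from $G_{F^+,\Sigma}$ to $G_{F,\Sigma}$ is injective on $H^1(-,\ad^0\rhobar_f)$. So $R\to R^+$ is surjective, and we have a closed immersion
\[
X^+:=\Spec R^+[1/p]\hookrightarrow X:=\Spec R[1/p].
\]
We denote by $\calX^+\subset\calX$ the rigid generic fibres. Their points are the closed points of $X^+\subset X$, with the same completed local rings. The representation of $G_{F,\Sigma}$ at a point $x$ is denoted by $\rho_x$.

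\begin{Definition}
A closed point of $X^+$ is \textbf{modular} if it comes from a cuspidal Hilbert eigenform of level $\Gamma_1(N)$ and regular algebraic weight. The \textbf{base-change locus} $X^{\mathrm{bc}}\subset X^+$ is the Zariski closure of the set of modular points.
\end{Definition}

Let $\bbT(K^p)$ be the big spherical Hecke algebra of $\GL_2/F$ of tame level $K^p$ (\cite[\S2.1]{GN}), and let $\frakm$ be its maximal ideal attached to $\rhobar$. By \cite{Scholze}, there is a deformation of $\rhobar$ over the reduced quotient $\bbT(K^p)_{\frakm}^{\mathrm{red}}$ whose Frobenius characteristic polynomials are the Hecke polynomials. Let $\bbT$ be the largest quotient of $\bbT(K^p)_{\frakm}^{\mathrm{red}}$ over which this deformation has determinant $\chi$. Then $R\to\bbT$ is surjective.

If $x$ is a modular point, the base change to $F$ of the corresponding form is cuspidal by Assumption \ref{Assumption: generic}. Its conductor divides $N\calO_F$, so it has non-zero $K^p$-invariants.

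\subsection{The eigenvariety}\label{subsection: eigenvariety}

Let $\Iw\subset\GL_2(\calO_F\otimes\Z_p)$ be the Iwahori subgroup and put $K:=K^p\Iw$. Let $T$ be the diagonal torus of $\GL_2(F\otimes\Q_p)$, let $T_0:=T\cap\Iw$, and let $\widehat T$ be the rigid space of characters of $T$. We use the two manifolds
\begin{align*}
S&:=\GL_2(F)\backslash\GL_2(\A_F)/KK_\infty\R^\times,\\
S'&:=\GL_2(F)\backslash\GL_2(\A_F)/KK_\infty(F\otimes\R)^\times,
\end{align*}
where $K_\infty$ is a maximal compact subgroup of $\GL_2(F\otimes\R)$.

W. Fu constructed eigenvarieties $\calE^i(K^p)_{\frakm}$, one for each cohomological degree $i$ (\cite[\S6]{Fu}; see also \cite[\S2]{McDonald}). Let
\[
\widetilde{\calE}\subset\bigl(\Spf\bbT(K^p)_{\frakm}^{\mathrm{red}}\bigr)^{\mathrm{rig}}\times\widehat T
\]
be their union, viewed as a reduced closed subspace. We write its points as $(x,\delta)$, where $\delta=(\delta_{u,1},\delta_{u,2})_{u}$ and $u$ runs over the places of $F$ above $p$. We incorporate into $\delta$ the fixed cyclotomic twist that appears in \cite{McDonald}. With this normalisation, McDonald's theorem reads as follows. It includes the case where $F$ is imaginary quadratic.

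\begin{Theorem}[{\cite[Theorem 1.1]{McDonald}}]\label{Theorem: McDonald}
Let $(x,\delta)$ be a point of $\widetilde{\calE}$ and let $u\mid p$. Then $\rho_x|_{G_{F_u}}$ has Sen weights $\wt(\delta_{u,1})$ and $\wt(\delta_{u,2})$. It is trianguline, with a parameter that agrees with $(\delta_{u,1},\delta_{u,2})$ up to algebraic characters.
\end{Theorem}

The \emph{weight} of $(x,\delta)$ is $\delta|_{T_0}$, and its \emph{slope} at $u$ is $v_p(\delta_{u,1}(p))$. A weight is \emph{classical} if its component at each $u$ is $(z^{-a_u},z^{-b_u})$ for integers $a_u<b_u$. A point of classical weight has \emph{non-critical slope} if its slope at every $u$ is less than $b_u-a_u$.

Let $\calW$ be the space of weights such that $\delta_{u,1}\delta_{u,2}=\chi$ on $\Z_p^\times$ for every $u$. It is smooth of dimension $2d$, and the map
\begin{equation}\label{eq: weight differences}
\calW\to\mathbb{A}^{2d},\qquad \delta\mapsto\bigl(\wt(\delta_{u,2})-\wt(\delta_{u,1})\bigr)_u
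\end{equation}
has discrete fibres.

\begin{Definition}
The \textbf{eigenvariety} $\calE\subset\calX\times\widehat T$ is the reduced closed subspace of $\widetilde{\calE}$ where $\det\rho_x=\chi$. A \textbf{finite-slope point} of $X$ is a point in the image of the projection $\pi:\calE\to\calX$.
\end{Definition}

\begin{Lemma}\label{Lemma: determinant}
The space $\calE$ is a union of connected components of the preimage of $\calW$ in $\widetilde{\calE}$.
\end{Lemma}
\begin{proof}
By Theorem \ref{Theorem: McDonald}, the ratio of $\det\rho_x|_{G_{F_u}}$ and $\delta_{u,1}\delta_{u,2}$ is algebraic of weight $0$, hence trivial. So $(x,\delta)$ lies over $\calW$ if and only if $\chi^{-1}\det\rho_x$ is unramified above $p$. This character is residually trivial. In that case, it therefore factors through the Galois group of the maximal abelian pro-$p$ extension of $F$ unramified outside $\Sigma\smallsetminus\{p\}$. This group is finite, so the character is locally constant over $\calW$.
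\end{proof}

We also need the local description of $\widetilde{\calE}$. For a weight $\kappa$, let $A_\kappa$ be the associated locally analytic induction to $\Iw$, and let $A_\Omega$ be its analogue over an affinoid $\Omega\subset\calW$. The centre of $\Iw$ acts on these modules by a power of the norm. Units of $F$ have norm $1$, so these modules define local systems on $S'$ as well as on $S$.

Fu's construction starts from the Borel--Serre complex of $S$ with coefficients in the locally analytic functions on $\Iw$. One takes invariants under the integral unipotent radical, passes to the finite-slope part and dualises. By the Iwahori decomposition, the derived fibre of the resulting complex at $\kappa$ is dual to the finite-slope part of the complex with coefficients in $A_\kappa$. The theory of slope decompositions and the control theorem (\cite{AS, Urban, Hansen}; see \cite{Fu} and \cite[\S2]{McDonald} for this setting, and \cite{BW-parabolic} for the slope condition place by place) give the following.
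\begin{enumerate}
\item[(E1)] Let $\kappa\in\calW$ and $h\geq0$. Over a sufficiently small affinoid neighbourhood $\Omega$ of $\kappa$, the Borel--Serre complexes of $S$ and $S'$ with coefficients in $A_\Omega$ have slope-$\leq h$ decompositions for $U_p=\prod_uU_u$. The slope-$\leq h$ parts are perfect complexes of $\calO(\Omega)$-modules, compatible with specialisation. The spherical Hecke operators and the $U_u$ act on them, and commute, in the derived category.
\item[(E2)] The support of $H^*(S,A_\Omega)^{\leq h}_{\frakm}$ is the part of $\widetilde{\calE}$ that lies over $\Omega$ and has total slope $\leq h$. In particular, the weight map $\calE\to\calW$ has discrete fibres.
\item[(E3)] Let $\kappa$ be classical and let $V_\kappa\subset A_\kappa$ be the algebraic subrepresentation. For both $S$ and $S'$, the map $H^*(-,V_\kappa)\to H^*(-,A_\kappa)$ is an isomorphism on generalised eigenspaces of non-critical slope.
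\end{enumerate}

\subsection{The dimension at classical points}\label{subsection: dimension}

Let $x$ be a modular point and let $v\mid p$ be a place of $F^+$. The local representation at $v$ is crystalline. We write $a_v<b_v$ for its Hodge--Tate weights. A \emph{refinement} is an ordering $(\alpha,\beta)$ of its Frobenius eigenvalues. It determines the parameter
\begin{equation}\label{eq: parameter}
\bigl(z^{-a_v}\unr(\alpha),\ z^{-b_v}\unr(\beta)\bigr),
\end{equation}
of slope $v_p(\alpha)-a_v$. The slopes of the two refinements are non-negative and add up to $b_v-a_v$. We may choose the refinements at $\tilde v$ and $\tilde v^c$ independently. A choice at every place of $F$ above $p$ gives a point $(x,\delta)$ of $\calX\times\widehat T$, which records the eigenvalues of a $p$-stabilisation of the base-change form.

\begin{Proposition}\label{Proposition: dimension}
If such a point $\xi=(x,\delta)$ has non-critical slope, then $\xi\in\calE$ and $\dim_\xi\calE\geq d$.
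\end{Proposition}
\begin{proof}
We apply Newton's argument to $S'$ and then pass to $S$. This avoids any appeal to Leopoldt's conjecture.

Let $\kappa$ be the weight of $\xi$, let $h$ be its total slope, and choose $\Omega$ as in (E1). Let $\Lambda$ be the completed local ring of $\Omega$ at $\kappa$, which is regular of dimension $2d$. Extend the slope-$\leq h$ complex of $S'$ to $\Lambda$. The Hecke operators generate a finite commutative $\Lambda$-algebra of endomorphisms of this complex in the derived category. This algebra is a product of local rings, so the eigensystem $\xi$ cuts out a direct summand $C$, which is again perfect.

By (E3), the cohomology of the derived fibre of $C$ is the generalised $\xi$-eigenspace of $H^*(S',V_\kappa)$. The eigensystem is cuspidal, so this eigenspace is non-zero and is concentrated in the degrees $d,\dots,2d$ (\cite{Harder}). Hence $C$ is represented by a non-acyclic complex of finite free $\Lambda$-modules in these degrees. By \cite[Lemma 6.2]{CG}, the support of $H^*(C)$ has codimension at most $d$ in $\Spec\Lambda$. So the support of $H^*(S',A_\Omega)^{\leq h}$ has dimension at least $d$ at $\xi$.

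The map $S\to S'$ is a fibre bundle whose fibres are real tori of dimension $d-1$. The determinant maps $S$ to a finite union of tori of that dimension, and it restricts on each fibre to a finite covering of one of them. Thus the rational cohomology of the fibres is spanned by restrictions of classes on $S$. By the Leray--Hirsch theorem, the Hecke-equivariant pullback $H^*(S',A_\Omega)\to H^*(S,A_\Omega)$ is injective. The result now follows from (E2) and Lemma \ref{Lemma: determinant}.
\end{proof}

\section{Families through base-change points}\label{section: families}

In \S\ref{subsection: two triangulations}, we show that two triangulations can persist in a family only if the difference of the weights is constant. We use this in \S\ref{subsection: Hilbert} to recover the dimension bound for the base-change locus, and in \S\ref{subsection: mixed} to show that the families through mixed points leave that locus.

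\subsection{Pairs of triangulations}\label{subsection: two triangulations}

The hypotheses of the next lemma are pointwise and allow for algebraic characters, so that Theorem \ref{Theorem: McDonald} applies directly.

\begin{Lemma}\label{Lemma: two triangulations}
Let $\calC$ be a reduced rigid space and let $\delta_1,\delta_2,\delta'_1,\delta'_2:\Q_p^\times\to\calO(\calC)^\times$ be continuous characters. Suppose that for every point $c\in\calC$ there is a $(\varphi,\Gamma)$-module $D_c$ of rank $2$ such that:
\begin{enumerate}
\item[(a)] at $c$, the Sen weights of $D_c$ are $\{\wt\delta_1,\wt\delta_2\}=\{\wt\delta'_1,\wt\delta'_2\}$;
\item[(b)] $D_c$ has triangulations whose parameters agree, up to algebraic characters, with the specialisations at $c$ of $(\delta_1,\delta_2)$ and of $(\delta'_1,\delta'_2)$ respectively.
\end{enumerate}
Suppose that at a point $c_0$ we have
\[
\wt\delta_1=\wt\delta'_1\neq\wt\delta_2=\wt\delta'_2\qquad\text{and}\qquad\delta_1(p)\neq\delta'_1(p).
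\]
Then $\wt\delta_2-\wt\delta_1$ and $\wt\delta'_2-\wt\delta'_1$ are constant near $c_0$.
\end{Lemma}
\begin{proof}
We may assume that $\calC$ is affinoid, that all its irreducible components contain $c_0$, and that the functions $\wt\delta_1-\wt\delta'_2$ and $\delta_1(p)-\delta'_1(p)$ vanish nowhere. By (a), we then have $\wt\delta_i=\wt\delta'_i$ everywhere, for $i=1,2$.

Fix a point $c$. At $c$, the character $\delta_1/\delta'_1$ is non-trivial and has weight $0$, so it is not algebraic. Let $L$ and $L'$ be the rank-one submodules of $D_c$ given by the two triangulations. There is then no non-zero map $L'\to L$. So $L'\not\subset L$, and the map $L'\to D_c/L$ is non-zero. It follows that $\delta'_1/\delta_2$ is algebraic at $c$.

Thus the function $\wt\delta_2-\wt\delta_1=\wt\delta_2-\wt\delta'_1$ takes only integer values on $\calC$. A non-constant function on a reduced irreducible affinoid takes uncountably many values. Hence this function is constant on each irreducible component, and so on $\calC$.
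\end{proof}

\subsection{Hilbert modular families}\label{subsection: Hilbert}

\begin{Definition}
A modular point is \textbf{good} if, at every place $v\mid p$ of $F^+$, the slopes of its two refinements are distinct and non-zero.
\end{Definition}

Every refinement of a good point has non-critical slope.

Let $x$ be a modular point, with a refinement of slope $s_v$ at each place $v\mid p$ of $F^+$. By the theory of the Hilbert eigenvariety (\cite{AIP}, or \cite{Coleman, Buzzard} if $F^+=\Q$), this refined point lies in a family of tame level $\Gamma_1(N)$ and fixed central character. More precisely, there is a connected reduced affinoid $\calB$, equidimensional of dimension $d$, with the following properties.
\begin{itemize}
\item It is finite over an affinoid open subset of the $d$-dimensional subspace of $\calW$ where the weights at $\tilde v$ and $\tilde v^c$ agree for all $v$.
\item It carries a map to $\calX^+$ and characters $(\delta_{v,1},\delta_{v,2})_v$ of constant slopes $s_v$. At some point of $\calB$, these specialise to $x$ and its parameters \eqref{eq: parameter}.
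\item The points of classical weight with all $b_v-a_v$ sufficiently large are Zariski dense in $\calB$. They come from classical forms of Iwahori level at $p$ (\cite{Coleman, PS}).
\end{itemize}
We map $\calB$ to $\calX\times\widehat T$ by using the characters at $v$ for both $\tilde v$ and $\tilde v^c$.

\begin{Lemma}\label{Lemma: good points}
Suppose that $s_v>0$ for all $v$. Then the points of $\calB$ that come from refined good points are Zariski dense in $\calB$, and $\calB$ maps into $\calE$. Consequently, good points are Zariski dense in $X^{\mathrm{bc}}$.
\end{Lemma}
\begin{proof}
Consider a classical point of $\calB$ with $b_v-a_v>2s_v+1$ for all $v$. An unramified twist of the Steinberg representation has slope $(b_v-a_v-1)/2$, so the corresponding form is unramified at $p$. Its slopes at $v$ satisfy $0<s_v<b_v-a_v-s_v$, so it is good. Such points are dense in $\calB$, and they map into the closed subspace $\calE$ by Proposition \ref{Proposition: dimension}. This proves the first two assertions. Every modular point has a refinement of positive slope at each $v$, so it lies in the closure of the good points.
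\end{proof}

The following bound is essentially due to \cite{GM} and \cite{Chenevier}. We include a proof in the form that we need.

\begin{Proposition}\label{Proposition: Hilbert fern}
Every irreducible component $Y$ of $X^{\mathrm{bc}}$ has dimension at least $2d$.
\end{Proposition}
\begin{proof}
Give $Y$ its reduced structure. Its regular locus is open and dense. By Lemma \ref{Lemma: good points}, we can choose a good point $x$ in this locus that lies on no other component of $X^{\mathrm{bc}}$. The rigid space $\calY$ attached to $Y$ is smooth of dimension $\dim Y$ at $x$.

Let $\calB$ (resp., $\calB'$) be a family through $x$ for the refinements of smaller (resp., larger) slope at every $v$, and let $\xi$ (resp., $\xi'$) be its base point. By Lemma \ref{Lemma: good points}, both families map into $X^{\mathrm{bc}}$. After shrinking them, we may assume that they map into the smooth locus of $\calY$. The diagonal of this locus is locally cut out by $\dim Y$ equations. Hence $\calC:=(\calB\times_{\calY}\calB')^{\mathrm{red}}$ satisfies
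\[
\dim_{(\xi,\xi')}\calC\geq2d-\dim Y.
\]

Both families map into $\calE$. By Theorem \ref{Theorem: McDonald} and \eqref{eq: parameter}, Lemma \ref{Lemma: two triangulations} applies at each $v$ to the two pairs of characters on $\calC$. Since \eqref{eq: weight differences} has discrete fibres, both weight maps $\calC\to\calW$ are constant near $(\xi,\xi')$. The weight maps of $\calB$ and $\calB'$ have finite fibres, so $(\xi,\xi')$ is isolated in $\calC$. Thus $\dim Y\geq2d$.
\end{proof}

\subsection{Mixed points}\label{subsection: mixed}

\begin{Definition}
Let $x$ be a good point. Its \textbf{mixed point} $x^{\mathrm{mix}}\in\calE$ is obtained by choosing, for every $v\mid p$, the refinement of smaller slope at $\tilde v$ and the refinement of larger slope at $\tilde v^c$.
\end{Definition}

\begin{Proposition}\label{Proposition: mixed}
Let $x$ be a good point. Then $\dim_{x^{\mathrm{mix}}}\calE\geq d$, and $x^{\mathrm{mix}}$ is an isolated point of $\pi^{-1}(\calX^+)$.
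\end{Proposition}
\begin{proof}
The first assertion is a case of Proposition \ref{Proposition: dimension}. Let $\calC:=\pi^{-1}(\calX^+)^{\mathrm{red}}$ and fix $v\mid p$. At any point $(y,\delta)$ of $\calC$, the representation $\rho_y$ extends to $G_{F^+}$. Its restrictions to the decomposition groups at $\tilde v$ and $\tilde v^c$ are therefore isomorphic representations of $G_{\Q_p}$.

We apply Theorem \ref{Theorem: McDonald} at both places. It shows that the characters
\[
(\delta_1,\delta_2):=(\delta_{\tilde v,1},\delta_{\tilde v,2})\qquad\text{and}\qquad(\delta'_1,\delta'_2):=(\delta_{\tilde v^c,1},\delta_{\tilde v^c,2})
\]
on $\calC$ satisfy conditions (a) and (b) of Lemma \ref{Lemma: two triangulations}. At $x^{\mathrm{mix}}$, both pairs have weights $(a_v,b_v)$, while $\delta_1(p)$ and $\delta'_1(p)$ have different valuations. So the lemma applies.

As $v$ was arbitrary, the composite of $\calC\to\calW$ with \eqref{eq: weight differences} is constant near $x^{\mathrm{mix}}$. Both maps have discrete fibres, the first by (E2). Hence $x^{\mathrm{mix}}$ is isolated in $\calC$.
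\end{proof}

\section{Density of finite-slope points}\label{section: density}

In \S\ref{subsection: fern}, we bound the dimension of the closure of the eigenvariety from below. We then compare this with upper bounds for the deformation space, in the unobstructed case in \S\ref{subsection: unobstructed} and in the Bianchi case in \S\ref{subsection: Bianchi}.

\subsection{The dimension of the fern}\label{subsection: fern}

Let $\calF\subset\calE$ be the union of the irreducible components that contain a mixed point, and let $Z\subset X$ be the Zariski closure of $\pi(\calF)$, with its reduced structure. By Lemma \ref{Lemma: good points},
\[
X^{\mathrm{bc}}\subset Z\subset\Spec\bbT[1/p].
\]
The set $\pi(\calF)$ meets each irreducible component of $Z$ in a dense subset.

\begin{Theorem}\label{Theorem: fern}
Every irreducible component $Y$ of $X^{\mathrm{bc}}$ is contained in an irreducible component $Z_Y$ of $Z$ with $\dim Z_Y\geq\dim Y+d\geq3d$.
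\end{Theorem}
\begin{proof}
Let $r$ be the dimension of the local ring of $Z$ at the generic point of $Y$. Choose $g_1,\dots,g_r\in R$ whose images form a system of parameters of this local ring. Then $Y$ is an irreducible component of $Z\cap V(g_1,\dots,g_r)$. Let $Y'$ be the union of the other irreducible components. By Lemma \ref{Lemma: good points}, there is a good point $x\in Y\smallsetminus Y'$.

Let $\calC\subset\calF$ be the zero locus of the functions $\pi^*g_1,\dots,\pi^*g_r$. It contains $x^{\mathrm{mix}}$. The spaces $\calF$ and $\calE$ agree near $x^{\mathrm{mix}}$, so Krull's height theorem and Proposition \ref{Proposition: mixed} give
\[
\dim_{x^{\mathrm{mix}}}\calC\geq d-r.
\]
On the other hand, $\pi(\calC)\subset Y\cup Y'$ and $x\notin Y'$. A neighbourhood of $x^{\mathrm{mix}}$ in $\calC$ therefore maps into $Y\subset X^+$. By Proposition \ref{Proposition: mixed} again, $\dim_{x^{\mathrm{mix}}}\calC=0$. Hence $r\geq d$.

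By the definition of $r$, some irreducible component $Z_Y$ of $Z$ contains $Y$ with codimension $r$. So $\dim Z_Y\geq\dim Y+d$, and we conclude by Proposition \ref{Proposition: Hilbert fern}.
\end{proof}

\subsection{The unobstructed case}\label{subsection: unobstructed}

\begin{Corollary}\label{Corollary: unobstructed}
Let $Y$ and $Z_Y$ be as in Theorem \ref{Theorem: fern}.
\begin{enumerate}
\item[(i)] If $H^2(G_{F,\Sigma},\ad^0\rho_y)=0$ for some closed point $y$ of $Y$, then $Z_Y$ is the unique irreducible component of $X$ containing $Y$, and it has dimension $3d$.
\item[(ii)] If $H^2(G_{F,\Sigma},\ad^0\rhobar)=0$, then the finite-slope points are Zariski dense in $\Spec R$, and $R\to\bbT$ is an isomorphism.
\end{enumerate}
\end{Corollary}
\begin{proof}
Let $M$ be $\ad^0\rho_y$ or $\ad^0\rhobar$. Since $\rhobar$ is absolutely irreducible and $p$ is odd, $H^0(G_{F,\Sigma},M)=0$. The field $F$ has $d$ complex places and no real ones, so the global Euler characteristic formula gives
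\[
\dim H^1(G_{F,\Sigma},M)-\dim H^2(G_{F,\Sigma},M)=3d.
\]

The completed local ring of $X$ at $y$ is the deformation ring of $\rho_y$ with fixed determinant (\cite[\S9]{Kisin}). In case (i), $X$ is therefore regular of dimension $3d$ at $y$. The unique irreducible component of $X$ through $y$ contains $Z_Y$, and it equals $Z_Y$ by Theorem \ref{Theorem: fern}.

In case (ii), $R$ is a power series ring over $\calO$ in $3d$ variables. So $X$ is irreducible of dimension $3d$, and $Z_Y=X$. An element of $R$ that vanishes at all finite-slope points is therefore zero. This applies in particular to the elements of the kernel of $R\to\bbT$.
\end{proof}

\subsection{The Bianchi case}\label{subsection: Bianchi}

From now on, $F$ is imaginary quadratic and $p\calO_F=\frakp\overline{\frakp}$. Thus $d=1$ and $S=S'$. A classical weight in $\calW$ is \emph{parallel} if $b_{\frakp}-a_{\frakp}=b_{\overline{\frakp}}-a_{\overline{\frakp}}$. Regular algebraic cuspidal automorphic representations of $\GL_2(\A_F)$ exist only in parallel weights (\cite{Harder}).

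\begin{Assumption}\label{Assumption: ordinary}
We have $p\geq7$, the form $f$ is ordinary at $p$, and the image of $\rhobar_f$ contains $\SL_2(\F_p)$.
\end{Assumption}

This implies Assumption \ref{Assumption: generic}. Indeed, $\SL_2(\F_p)$ is perfect and $F(\zeta_p)/\Q$ is abelian, so $\rhobar(G_{F(\zeta_p)})$ contains $\SL_2(\F_p)$. By Chebotarev's theorem, there is a prime $\ell\notin\Sigma$ that splits completely in $F(\zeta_p)$ and at which $\rhobar_f$ has Frobenius eigenvalues $2$ and $1/2$. Their ratio is not $1$, and $\ell=1$ in $k$.

We use the following case of the ordinary automorphy lifting theorem over CM fields.

\begin{Theorem}[{\cite[Theorem 6.1.2]{ACC}}]\label{Theorem: ACC}
Suppose that Assumption \ref{Assumption: ordinary} holds. Let $\rho:G_{F,\Sigma}\to\GL_2(\overline{\Q}_p)$ be a lift of $\rhobar$. Suppose that, for $u=\frakp$ and $u=\overline{\frakp}$, there is a $G_{F_u}$-stable line such that inertia acts by $\varepsilon^{-a_u}$ on the line and by $\varepsilon^{-b_u}$ on the quotient, for integers $a_u<b_u$. Then $\rho$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$ of the corresponding weight.
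\end{Theorem}

Let us check the remaining hypotheses of \emph{loc.\ cit.} A representation of this shape is semistable. The base change of $f$ is an ordinary cuspidal lift of $\rhobar$. The group $\rhobar(G_{F(\zeta_p)})$ is enormous, because it contains $\SL_2(\F_p)$ and $p\geq7$. Finally, by Dickson's classification, the abelianisation of the projective image of $\rhobar$ has order at most $2$, whereas $[F(\zeta_p):F]=p-1$. So some element of $G_F\smallsetminus G_{F(\zeta_p)}$ has scalar image under $\rhobar$.

The use of automorphy lifting to rule out non-parallel weights, as in the next proof, goes back to \cite{Calegari}.

\begin{Proposition}\label{Proposition: upper bound}
Suppose that Assumption \ref{Assumption: ordinary} holds, and let $x_f\in X$ be the point defined by $f$. Then $\dim_{x_f}X\leq3$.
\end{Proposition}
\begin{proof}
Let $\calN\subset\calX\times\mathbb{P}^1\times\mathbb{P}^1$ be the closed subspace of triples $(x,L_{\frakp},L_{\overline{\frakp}})$, where $L_u$ is a $G_{F_u}$-stable line in $\rho_x$. The actions of inertia on $L_u$ and on the quotient define a map $\calN\to\calW$. Let $a<b$ be the Hodge--Tate weights of $\rho_f$. Since $f$ is ordinary, there is a point $\xi\in\calN$ above $x_f$ at which $G_{F_u}$ acts on $L_u$ and on the quotient by crystalline characters $\psi_1$ and $\psi_2$, of weights $a$ and $b$.

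The character $\psi_2/\psi_1$ has positive weight, so it is neither $1$ nor $\varepsilon$. Hence $H^0(F_u,\psi_2/\psi_1)=0$ and $\dim H^1(F_u,\psi_2/\psi_1)=1$. The first equality shows that the locus in $\Spec\widehat{\calO}_{X,x_f}$ over which $L_u$ deforms is a closed subscheme, say with ideal $J_u$. The obstruction to deforming $L_u$ embeds the dual of $J_u/\frakm_{x_f}J_u$ into $H^1(F_u,\psi_2/\psi_1)$, so $J_u$ is principal. The completed local ring of $\calN$ at $\xi$ is $\widehat{\calO}_{X,x_f}/(J_{\frakp}+J_{\overline{\frakp}})$. Therefore
\[
\dim_\xi\calN\geq\dim_{x_f}X-2.
\]

By Theorem \ref{Theorem: ACC}, every point of $\calN$ of classical weight is automorphic. There are only countably many regular algebraic cuspidal representations, and at such a point the lines $L_u$ are determined by $\rho_x$. So the fibre of $\calN\to\calW$ through $\xi$ is countable, hence discrete.

Suppose that $\dim_{x_f}X\geq4$. Then $\dim_\xi\calN\geq2=\dim\calW$. By the openness property, the image of $\calN$ contains a neighbourhood of the weight of $\xi$. If $m$ is a positive multiple of $(p-1)p^n$ with $n$ large, this neighbourhood contains the classical weight given by $(a,b)$ at $\frakp$ and by $(a-m,b+m)$ at $\overline{\frakp}$. This weight is not parallel, which contradicts Theorem \ref{Theorem: ACC}.
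\end{proof}

The next result needs only Assumption \ref{Assumption: generic}. Its first step is the usual argument that the Bianchi eigenvariety is a curve at classical points (see \cite[\S3.3]{BW}).

\begin{Proposition}\label{Proposition: crystalline}
The points $(y,\delta)$ such that $\rho_y$ is crystalline at $\frakp$ are Zariski dense in $\calF$.
\end{Proposition}
\begin{proof}
Let $\calC$ be an irreducible component of $\calE$ through a mixed point $\xi$, whose Hodge--Tate weights are $(a,b)$ at both places. Let $\calU\subset\calC$ be an affinoid neighbourhood of $\xi$ on which both slopes are constant.

No point of $\calU$ has the classical weight given by $(a,b)$ at $\frakp$ and by $(a-m,b+m)$ at $\overline{\frakp}$, with $m>0$. Such a point would have non-critical slope, so it would be classical by (E3). It would be cuspidal because $\rhobar$ is irreducible, yet its weight is not parallel. By the openness property, this excludes $\dim\calC=2$. So $\calC$ is a curve, by Proposition \ref{Proposition: mixed}. The weight at $\frakp$ is not constant on $\calC$. Otherwise, the weight at $\overline{\frakp}$ would be non-constant, and the openness property would again produce an excluded point.

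It follows that $\calU$ contains, for infinitely many $m>0$, a point $(y,\delta)$ whose weight at $\frakp$ is $(z^{-a'},z^{-b'})$ with $(a',b')=(a-m,b+m)$. Let $s$ be the slope at $\frakp$, and keep only the points with $b'-a'>2s+1$. They form an infinite subset of an affinoid in the irreducible curve $\calC$, so they are Zariski dense in $\calC$.

At such a point, Theorem \ref{Theorem: McDonald} gives a triangulation of $\rho_y|_{G_{F_{\frakp}}}$. The weights of its parameter are the Sen weights $a'$ and $b'$ in some order. So its first character is $\delta_{\frakp,1}$ or $z^{a'-b'}\delta_{\frakp,1}$. The latter has slope $s+a'-b'<0$, which is impossible for a submodule of an \'etale $(\varphi,\Gamma)$-module. The graded pieces are therefore crystalline, with increasing weights $a'<b'$. By \cite[Proposition 2.3.4]{BC}, the representation is de Rham, and hence it is semistable. Its Frobenius eigenvalues have valuations $a'+s$ and $b'-s$, which differ by more than $1$. So the monodromy operator vanishes.
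\end{proof}

\begin{Theorem}\label{Theorem: Bianchi}
Suppose that Assumption \ref{Assumption: ordinary} holds, and let $Y$ be an irreducible component of $X^{\mathrm{bc}}$ containing $x_f$. Then $Z_Y$ has dimension $3$ and is an irreducible component of both $X$ and $\Spec\bbT[1/p]$. The finite-slope points that are crystalline at $\frakp$ are Zariski dense in $Z_Y$.
\end{Theorem}
\begin{proof}
The irreducible closed set $Z_Y$ contains $x_f$ and has dimension at least $3$ by Theorem \ref{Theorem: fern}. By Proposition \ref{Proposition: upper bound}, every irreducible component of $X$ through $x_f$ has dimension at most $3$. So $Z_Y$ is one of these components. As $Z_Y\subset\Spec\bbT[1/p]\subset X$, it is also a component of $\Spec\bbT[1/p]$. By Proposition \ref{Proposition: crystalline}, the points of $\pi(\calF)$ that are crystalline at $\frakp$ are dense in $Z$. They are therefore dense in its irreducible component $Z_Y$.
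\end{proof}

\end{document}
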